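\documentclass[11pt,letterpaper]{amsart}
\usepackage{amssymb,mathtools}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fG}{\mathfrak{G}}
\newcommand{\Ai}{\operatorname{Ai}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\step}[1]{\medskip\noindent\textbf{Step #1.}}

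\title{Convergence of non-integrable path ensembles to the Airy line ensemble}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider non-intersecting lattice paths that interact through a general short-range interaction of fixed strength and are confined by a field varying on scale $N$. Such ensembles describe the atomic steps next to a crystal facet. Assuming that the interaction does not bind paths together, we prove that the outermost paths, rescaled by $N^{2/3}$ along the facet edge and by $N^{1/3}$ across it, converge to the Airy line ensemble. The theorem covers all short-range repulsive interactions, the Hall--Littlewood interaction, and the XXZ interaction for every $\Delta<1$. A second theorem treats the staggered six-vertex model in a field gradient. The proofs use no exact formula, no monotonicity and no information about the bulk. They rest on a local energy inequality, which forces the edge of the system into the ground state of free fermions in a linear potential.
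\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}\label{S1}

\subsection{Preface}\label{S1.1}
The Airy process was found by Pr\"ahofer and Spohn \cite{PS02} as the scaling limit of a growing interface. It is the top curve of an infinite ordered family, the Airy line ensemble \cite{CH14}, which is expected to arise in two kinds of systems. The first are the growth models of the Kardar--Parisi--Zhang (KPZ) class. The second are crystals in equilibrium. Next to a flat facet the surface of a crystal is a staircase of atomic steps. The steps are non-intersecting paths, and the outermost one is the boundary of the facet. In both settings the limit should not depend on the microscopic rules. For facets this was argued by Ferrari, Pr\"ahofer and Spohn \cite{FPS04}. For the closely related edge of a trapped one-dimensional quantum gas it was predicted, and tested numerically, by St\'ephan \cite{Ste19}.

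The first rigorous results concerned determinantal models, in which the paths feel each other only through the ban on intersections \cite{PS02,FS03}. Dimitrov \cite{Dim20} went beyond this class. He proved, for small parameters, that the two-point distribution of the stochastic six-vertex model converges to that of the Airy process. His theorem is also a statement about a facet: it describes the outermost step of a Hall--Littlewood plane partition, whose steps interact through their gaps. Aggarwal, Corwin and Hegde \cite{ACH24a,ACH24b} have since removed the restrictions on the parameters and on the number of points. Analogous results are known for the KPZ equation \cite{Wu23} and the log-gamma polymer \cite{Zha25}.

Each of these proofs starts from an exact solution. The results we know for non-integrable models perturb TASEP \cite{QS23,DZ24}, or use an explicit joint density as for $\beta$-ensembles \cite{BEY14}, or concern paths with no interaction other than avoidance \cite{IVW18}. For a macroscopic number of steps with a generic interaction of fixed strength we know of no proof even of the exponent $1/3$.

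\medskip
\textbf{In this paper we prove that, at a straight facet edge, the outermost steps converge to the full Airy line ensemble for every short-range interaction satisfying a no-binding condition. Neither the model nor its one-time distribution needs to be solvable.}
\medskip

The models are defined in Section \ref{S1.2}, where we also state the results and their limits. Section \ref{S1.3} describes the proof, and Section \ref{S7} relates it to earlier work.

\subsection{Main results}\label{S1.2}
The \emph{extended Airy kernel} is
\begin{equation}\label{AiryK}
A(t,x;t',x')=\begin{cases}\phantom{-}\int_0^\infty e^{-\lambda(t-t')}\Ai(x+\lambda)\Ai(x'+\lambda)\,d\lambda,& t\ge t',\\[2pt] -\int_{-\infty}^0 e^{-\lambda(t-t')}\Ai(x+\lambda)\Ai(x'+\lambda)\,d\lambda,& t<t'.\end{cases}
\end{equation}
The \emph{Airy line ensemble} is the family of continuous random curves $\mathcal A_1>\mathcal A_2>\cdots$ such that, for any $t_1<\dots<t_k$, the points $(t_i,\mathcal A_j(t_i))$ form a determinantal process with kernel $A$ \cite{PS02,CH14}. The curve $\mathcal A_1$ is the Airy process.

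Throughout, $N$ is a large even integer and $\Lambda=\{-N+1,\dots,N\}$. We fix a continuous function $V:[-1,1]\to\R$, differentiable at $0$, with
\begin{equation}\label{Vass}
V(0)=0,\qquad \sigma:=V'(0)>0,\qquad V>0\text{ on }(0,1],
\end{equation}
and we put $v_x=V(x/N)$. The facet will lie to the right of the origin. A linear $V$ corresponds to weighting the surface by its volume.

\subsubsection*{Interacting steps}
A \emph{configuration} is a finite set $\eta\subset\Z$. We write $\eta\sim\eta'$ if $\eta'$ is obtained by moving one point of $\eta$ to an empty neighbouring site. Let $K$ be the matrix with $K(\eta,\eta)=2|\eta|$, with $K(\eta,\eta')=-1$ for $\eta\sim\eta'$, and with all other entries zero.

For $r\ge2$ let $\Phi_r$ be a real symmetric matrix indexed by the subsets of $\{1,\dots,r\}$. We require $\Phi_r(\zeta,\zeta')=0$ unless $|\zeta|=|\zeta'|\ge2$ and either $\zeta=\zeta'$ or $\zeta\sim\zeta'$. For an interval $I\subset\Z$ with $r$ sites, $\Phi_I$ acts as $\Phi_r$ on $\eta\cap I$ and leaves the rest of $\eta$ unchanged. The \emph{interaction} is $W=\sum_I\Phi_I$. Its diagonal entries are an energy, and its off-diagonal entries modify the weights of jumps.

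\begin{definition}\label{Stable}
The interaction $W$ is \emph{stable} if
\begin{enumerate}
\item $\sum_r r^3\|\Phi_r\|<\infty$, where $\|\cdot\|$ is the operator norm;
\item $J(\eta,\eta'):=1-W(\eta,\eta')>0$ whenever $\eta\sim\eta'$;
\item for some $\kappa\in(0,1]$ we have $K+W\ge\kappa K$ as quadratic forms on finitely supported functions.
\end{enumerate}
\end{definition}

Condition (3) is the no-binding condition. Consider $\beta$-periodic trajectories $(\eta_s)_{s\in\R}$ of subsets of $\Lambda$ that evolve by jumps $\eta\sim\eta'$. With respect to Lebesgue measure on the jump times, give such a trajectory the weight
\begin{equation}\label{Weight}
\prod_{\text{jumps }s\in[0,\beta)}J(\eta_{s-},\eta_s)\cdot\exp\Big(-\int_0^\beta\Big[2|\eta_s|+W(\eta_s,\eta_s)+\sum_{x\in\eta_s}v_x\Big]ds\Big).
\end{equation}
The number of paths is not prescribed. As $\beta\to\infty$ the normalized measure converges to a mixture of stationary processes, one for each number of paths that minimizes the free energy. Let $\mathbb P_N$ be any one of them, and let $X_1(s)>X_2(s)>\cdots$ be the points of $\eta_s$.

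\begin{theorem}\label{Main1}
Let $W$ be a stable interaction and put $\ell=(N/\sigma)^{1/3}$. Under $\mathbb P_N$, as $N\to\infty$,
\[
\big(\ell^{-1}X_k(\ell^2t)\big)_{k\ge1,\,t\in\R}\ \Longrightarrow\ \big(\mathcal A_k(t)\big)_{k\ge1,\,t\in\R}.
\]
\end{theorem}

The convergence means that, for each $k$, the first $k$ paths exist for large $N$ and converge jointly in law, uniformly on compact time intervals. The centering and the scaling do not depend on $W$.

\begin{remark}\label{Examples}
The following interactions are stable; the verification is in Section \ref{S6}.
\begin{enumerate}
\item[(a)] Any interaction satisfying (1) with $W(\eta,\eta)\ge0$ and $\kappa\le J\le1$. This includes every pair potential $U\ge0$ with $\sum_r r^3U(r)<\infty$, of arbitrary strength.
\item[(b)] Any interaction, of either sign, with $\sum_r r^3\|\Phi_r\|\le1/2$.
\item[(c)] The Hall--Littlewood interaction with parameter $q\in[0,1)$. Here $W(\eta,\eta)=0$ and $J^2=(1-q^{m_-+1})(1-q^{m_++1})$, where $m_\pm$ count the consecutive empty sites on the two sides of the bond being crossed. These are the symmetrized one-box weights of the process in \cite{Dim20}.
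\item[(d)] The XXZ interaction $W=-2\Delta\sum_x\mathbf 1\{x,x+1\in\eta\}$ for every $\Delta<1$.
\end{enumerate}
The threshold in (d) is the physical one: for $\Delta>1$ a long block of adjacent steps has negative energy.
\end{remark}

\subsubsection*{The six-vertex model}
Draw the square lattice diagonally, with vertices $(x,j)$, where $-N<x<N$, $j\in\Z$ and $x\equiv j \pmod 2$. Paths move upward and occupy sites of $\Lambda$ between consecutive rows. The vertex $(x,j)$ has one incoming and one outgoing edge at each of the sites $x$ and $x+1$, and an edge carries at most one path. In even rows the two end sites of $\Lambda$ are passed freely.

Fix $\rho_o,\rho_e,w_o,w_e\in(0,1)$. Let $(\rho_x,w_x)$ equal $(\rho_o,w_o)$ for odd $x$ and $(\rho_e,w_e)$ for even $x$. The vertex weights are
\[
\begin{array}{c|c|c|c}
\text{no path}&\text{one path, changing site}&\text{one path, keeping its site}&\text{two paths}\\ \hline
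1&\tfrac12(1-\rho_x)e^{-v_x}&\tfrac12(1+\rho_x)e^{-v_x}&w_xe^{-2v_x}
\end{array}
\]
Impose periodic boundary conditions in $j$ and let the period tend to infinity. As before, let $\mathbb P_N$ be any one of the components of the limit with a fixed number of paths. Let $X_k(s)$ be the site at which the $k$-th path from the right enters row $2\lfloor s\rfloor+1$.

\begin{theorem}\label{Main2}
Put
\[
D=\frac{(1-\rho_o)(1-\rho_e)}{1-\rho_o\rho_e},\qquad \ell=\Big(\frac{DN}{2\sigma}\Big)^{1/3}.
\]
Under $\mathbb P_N$, as $N\to\infty$,
\[
\big(\ell^{-1}X_k(\ell^2t/D)\big)_{k\ge1,\,t\in\R}\ \Longrightarrow\ \big(\mathcal A_k(t)\big)_{k\ge1,\,t\in\R}.
\]
\end{theorem}

\begin{remark}
Without staggering this is the symmetric six-vertex model with weights $\mathrm{a,b,c}$ in a slowly varying electric field, where $\rho=(\mathrm c-\mathrm b)/(\mathrm c+\mathrm b)$ and $w=\mathrm a^2/(\mathrm b+\mathrm c)^2$. The theorem covers all weights with $\mathrm b<\mathrm c$ and $\Delta=(\mathrm a^2+\mathrm b^2-\mathrm c^2)/(2\mathrm{ab})<1$, in particular the whole antiferroelectric phase. No Bethe ansatz is known in a field gradient, nor for a generic staggering.
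\end{remark}

\begin{remark}\label{Limits}
Our results concern equilibrium ensembles that are stationary along the facet edge, with the number of paths selected by the field. We do not prove universality for non-integrable growth models. We also do not treat a prescribed number of paths, or curved facet boundaries such as those of plane partitions. The proof needs a self-adjoint transfer operator whose top eigenvector describes the ensemble.
\end{remark}

\subsection{Outline}\label{S1.3}
In Section \ref{S2} both models are written in terms of lattice fermions $a_x$. Multi-time expectations become matrix elements, in a vector $\psi$, of a semigroup whose rescaled generator $G$ satisfies $G\ge0$ and $G\psi=0$. We never compute $\psi$ or the ground state energy. We only use that no operation performed on a vector can bring its energy below zero.

This positivity is used twice. First, we remove all paths to the right of a smooth cutoff. The energy cannot become negative, and this bounds the kinetic energy to the right of the cutoff by the kinetic energy in the cutoff region. Iterating towards the bulk gives Proposition \ref{PropA}: every vector of bounded energy has kinetic energy $O(\ell^{-2})$ within distance $O(\ell)$ of the edge.

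For fermions, small kinetic energy makes close encounters rare. It follows (Proposition \ref{PropB}) that a fermion created in a smooth wave packet $u$ near the edge evolves as if it were free, under the Airy operator $\fh=-d^2/dy^2+y$.

The second use of positivity identifies the limit. Creating a fermion in the negative spectral subspace of $\fh$ would lower the energy, and so would annihilating one in the positive subspace. Hence the first subspace is full and the second is empty. This determines the limiting state, and Wick's theorem gives the kernel \eqref{AiryK}.

Section \ref{S3} deduces both theorems from the two propositions. The propositions are proved in Section \ref{S4} for interacting steps and in Section \ref{S5} for the six-vertex model. Section \ref{S6} contains the elementary proofs postponed from Sections \ref{S1} and \ref{S2}.

\section{The fermionic representation}\label{S2}

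\subsection{Definitions and notation}\label{S2.1}
Intervals are understood to be intersected with $\Z$, and $d=\lceil\ell\rceil$. Constants $c,C>0$ do not depend on $N$ and may change from line to line. In both models $N\asymp\ell^3$, so \eqref{Vass} gives
\begin{equation}\label{vbounds}
|v_x|\le C|x|\ell^{-3},\qquad v_x\ge c\,x\ell^{-3}\quad\text{for }x\ge0 .
\end{equation}

Let $\F$ be the space of finitely supported complex functions on configurations, with orthonormal basis $|\eta\ra$. Let $\F_\Lambda$ be the span of the $|\eta\ra$ with $\eta\subset\Lambda$. We identify $\F$ with a fermionic Fock space by
\[
|\{x_1<\dots<x_n\}\ra=a^*_{x_1}\cdots a^*_{x_n}|\varnothing\ra,\qquad \{a_x,a_y^*\}=\delta_{xy},\qquad \{a_x,a_y\}=0 .
\]
Put $a^*(f)=\sum_xf(x)a_x^*$ and $a(f)=a^*(f)^*$. We write $a^\#(f)$ for either one; its norm is $\|f\|$. For a one-particle operator $h$, the additive and multiplicative second quantizations are $d\Gamma(h)$ and $\Gamma(h)$. We abbreviate $\la\varphi,X\varphi\ra$ to $\la X\ra_\varphi$.

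An operator is \emph{supported} in an interval $I$ if it is a polynomial in $a_x,a_x^*$ with $x\in I$. By the Jordan--Wigner transformation, a number-conserving matrix that acts only on $\eta\cap I$ is an even operator supported in $I$. It therefore commutes with $a_y$ and $a_y^*$ for $y\notin I$. Define
\[
n_x=a_x^*a_x,\qquad k_x=(a_{x+1}-a_x)^*(a_{x+1}-a_x),\qquad \cN_I=\sum_{x\in I}n_x,\qquad K_I=\sum_{x:\ x,x+1\in I}k_x .
\]
Then $K=\sum_xk_x$. Let $P_I$ be the projection onto configurations with at least two points in $I$, and let $e_I=|I|^{-1/2}\mathbf 1_I$. The next lemma is the only form of the exclusion principle that we need. It is proved in Section \ref{S6}.

\begin{lemma}\label{Local}
Let $I$ be an interval with $r$ sites.
\begin{enumerate}
\item[(a)] $P_I\le\cN_I-a^*(e_I)a(e_I)\le\frac14r^2K_I$.
\item[(b)] If $X$ is supported in $I$ and $X|\varnothing\ra=0$, then for all $\varphi$
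\[
\|X\varphi\|\le\tfrac r2\|X\|\,\|K_I^{1/2}\varphi\|+\big\|Xa^*(e_I)|\varnothing\ra\big\|\,\|\cN_I^{1/2}\varphi\| .
\]
\item[(c)] If $\varepsilon\in(0,1)$, $m\ge1$ and $r\le C_0m\ell$, then
\[
m\ell^{-2}\cN_I\le\varepsilon K_I+C(\varepsilon,C_0)\,m^{5/2}\ell^{-2}.
\]
\end{enumerate}
\end{lemma}

\subsection{Transfer operators}\label{S2.2}
\emph{Interacting steps.} Put $\cV=\sum_{x\in\Lambda}v_xn_x$. Let $H$ be the compression of $K+W+\cV$ to $\F_\Lambda$, and let $E_0$ be its lowest eigenvalue. The weights \eqref{Weight} are the terms of the Dyson expansion of $\operatorname{tr}e^{-\beta H}$. We set
\[
\tau=\ell^2,\qquad \Theta=e^{-(H-E_0)},\qquad G=\tau(H-E_0).
\]

\emph{Six-vertex model.} Let $g_x$ be the matrix of weights of a vertex in column $x$ when $v_x=0$. Consider the following four states of the sites $x,x+1$: the empty state, the symmetric and the antisymmetric one-particle state, and the full state. On these states $g_x$ has eigenvalues $1,1,\rho_x,w_x$, and $k_x$ has eigenvalues $0,0,2,2$. With $\cN_x=n_x+n_{x+1}$ put
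\[
R_x=g_xe^{-v_x\cN_x},\qquad S_x=R_x^{1/2},\qquad \cO=\prod_{x\text{ odd}}S_x,\qquad \cE=\prod_{x\text{ even}}S_x,\qquad B=\cE\cO .
\]
We call the $S_x$ \emph{gates}. They have non-negative entries. The two-row transfer matrix $\cE^2\cO^2$ is conjugate, by $\cO$, to the positive definite matrix $T=B^*B$. We set
\[
\tau=\ell^2/D,\qquad \Theta=T/\|T\|,\qquad G=\tau(1-\Theta).
\]

In both cases $G\ge0$, and $\Theta$ is irreducible on each sector with a fixed number of particles. The measure $\mathbb P_N$ corresponds to a sector in which $G$ has the eigenvalue $0$. Let $\psi$ be the Perron--Frobenius unit vector of this sector, so that $G\psi=0$. Let $(\eta_s)$ be the stationary reversible Markov chain with transition probabilities $\Theta^s(\eta,\eta')\psi(\eta')/\psi(\eta)$. For $s_1<\dots<s_k$ and functions $F_i$, viewed as diagonal operators,
\begin{equation}\label{Multi}
\E\Big[\prod_{i=1}^kF_i(\eta_{s_i})\Big]=\la\psi,F_1\Theta^{s_2-s_1}F_2\cdots\Theta^{s_k-s_{k-1}}F_k\psi\ra .
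\end{equation}

For interacting steps this chain has law $\mathbb P_N$. For the six-vertex model, time is discrete and the operators $\cN_x$ with $x$ odd commute with $\cO$. The process $(\cN_x)_{x\text{ odd}}$ therefore has the same law for the chain as for the configurations entering the odd rows. It determines each $X_k$ up to one site, so it suffices to prove Theorem \ref{Main2} for the chain. In both models the spectral theorem gives
\begin{equation}\label{Semi}
\|\Theta^{s}-e^{-tG}\|\to0\qquad\text{whenever } s/\tau\to t>0 .
\end{equation}

\section{Multi-point convergence}\label{S3}

\subsection{Scaling regime}\label{S3.1}
Let $\Pi_M$ be the spectral projection $\mathbf 1\{G\le M\}$. For an integer $m\ge1$ put
\[
\|\varphi\|_m^2=\|\varphi\|^2+\ell^2\la K_{[-m\ell,m\ell]}\ra_\varphi .
\]
By Lemma \ref{Local}(c),
\begin{equation}\label{Nbound}
\la\cN_{[-m\ell,m\ell]}\ra_\varphi\le C(m)\|\varphi\|_m^2 .
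\end{equation}

The Airy operator $\fh=-d^2/dy^2+y$ is essentially self-adjoint on $C_c^\infty(\R)$. It is diagonalized by the functions $\Ai(\cdot+\lambda)$, with eigenvalue $-\lambda$, and its spectrum is purely absolutely continuous. Put $P_-=\mathbf 1\{\fh<0\}$ and $P_+=1-P_-$.

Define contractions $\cI:L^2(\R)\to\ell^2(\Lambda)$ and rescaled fields $\alpha_N^\#$ by
\[
(\cI u)(x)=\ell^{1/2}\int_{x/\ell}^{(x+1)/\ell}u(y)\,dy,\qquad \alpha_N^\#(u)=a^\#(\cI u).
\]
Then $\la\cI u,\cI u'\ra\to\la u,u'\ra$. We call a sequence $f=f_N\in\ell^2(\Lambda)$ \emph{regular} if, for some $C$,
\[
\operatorname{supp}f\subset[-C\ell,C\ell],\qquad |f(x)|\le C\ell^{-1/2},\qquad |f(x+1)-f(x)|\le C\ell^{-3/2}.
\]

The following two propositions hold in both models. They are proved in Sections \ref{S4} and \ref{S5}.

\begin{proposition}\label{PropA}
For all $m,M\ge1$ there is $C$ such that, for large $N$,
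\[
\|\Pi_M\varphi\|_m\le C\|\varphi\|\quad\text{for all }\varphi\in\F_\Lambda,\qquad\text{and}\qquad \sum_{x>0}x\la n_x\ra_\psi\le C\ell .
\]
\end{proposition}

\begin{proposition}\label{PropB}
Let $u\in C_c^\infty(\R)$. There are $m$, $C$ and a regular sequence $f$ with $\|f-\cI u\|\to0$ such that, for large $N$,
\begin{equation}\label{B1}
|\la\chi,[G,a^*(f)]\varphi\ra|\le C\|\chi\|_m\|\varphi\|_m\qquad\text{for all }\chi,\varphi\in\F_\Lambda .
\end{equation}
Moreover, for every $M$,
\begin{equation}\label{B2}
\lim_{N\to\infty}\big\|\Pi_M\big([G,\alpha_N^*(u)]-\alpha_N^*(\fh u)\big)\Pi_M\big\|=0 .
\end{equation}
\end{proposition}

\subsection{Proof of Theorems \ref{Main1} and \ref{Main2}}\label{S3.2}
There are six steps. The first four identify the limit of the fermion fields, the fifth passes to particle positions, and the last proves tightness.

For sequences of vectors indexed by $N$, we write $\varphi\approx\varphi'$ if $\|\varphi-\varphi'\|\to0$. A bounded sequence $\varphi$ is \emph{low} if
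\[
\lim_{M\to\infty}\limsup_{N\to\infty}\|(1-\Pi_M)\varphi\|=0 .
\]

\step{1} We show that if $\varphi$ is low and $u\in L^2(\R)$, then $\alpha_N^\#(u)\varphi$ is low.

Since $\|\alpha_N^\#(u)\|\le\|u\|$, we may assume that $\varphi=\Pi_M\varphi$, that $\|\varphi\|\le1$ and that $u\in C_c^\infty(\R)$. We may also replace $\cI u$ by the sequence $f$ of Proposition \ref{PropB}. Let $\chi=a^\#(f)\varphi$. The operator $a_{x+1}-a_x$ anticommutes with $a(f)$, and its anticommutator with $a^*(f)$ is $f(x+1)-f(x)$. Since $f$ is regular, $\|\chi\|_m\le C\|\varphi\|_m$, and this is bounded by Proposition \ref{PropA}. By \eqref{B1} or its adjoint,
\[
\la G\ra_\chi=\la\chi,a^\#(f)G\varphi\ra+\la\chi,[G,a^\#(f)]\varphi\ra\le C .
\]
Hence $\|(1-\Pi_{M'})\chi\|^2\le C/M'$ for all $M'$.

\step{2} We show that, for low $\varphi$, $u\in L^2(\R)$ and $t\in\R$,
\begin{equation}\label{Real}
e^{itG}\alpha_N^\#(u)\varphi\approx\alpha_N^\#(e^{it\fh}u)\,e^{itG}\varphi .
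\end{equation}

The norm in \eqref{B2} is at most $2M\|u\|+\|\fh u\|$. As $C_c^\infty(\R)$ is a core, \eqref{B2} extends to every $u$ in the domain of $\fh$. For such $u$ put $u_s=e^{i(t-s)\fh}u$. Then
\[
\frac{d}{ds}\,\Pi_Me^{isG}\alpha_N^*(u_s)e^{-isG}\Pi_M=ie^{isG}\,\Pi_M\big([G,\alpha_N^*(u_s)]-\alpha_N^*(\fh u_s)\big)\Pi_M\,e^{-isG}.
\]
Integrate from $0$ to $t$ and use dominated convergence. This shows that
\[
Z:=e^{itG}\alpha_N^*(u)e^{-itG}-\alpha_N^*(e^{it\fh}u)\qquad\text{satisfies}\qquad\|\Pi_MZ\Pi_M\|\to0 .
\]
By density the same holds for all $u\in L^2(\R)$. If $\varphi$ is low, then so are $Z\varphi$ and $Z^*\varphi$, by Step 1. Letting $M\to\infty$ gives $Z\varphi\approx0\approx Z^*\varphi$. Applied to the low sequence $e^{itG}\varphi$, this is \eqref{Real}.

\step{3} We show that for every $u\in L^2(\R)$
\begin{equation}\label{Sea}
\alpha_N^*(P_-u)\psi\approx0,\qquad \alpha_N(P_+u)\psi\approx0 .
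\end{equation}

Let $F\in C_c^\infty(\R)$ be real and supported in $(-\infty,0)$. Take $\varphi=\psi$ in \eqref{Real} and integrate against the Fourier transform of $F$. Since $\alpha_N^*$ is linear and $\alpha_N$ is antilinear,
\[
F(G)\alpha_N^*(u)\psi\approx\alpha_N^*(F(\fh)u)\psi,\qquad F(G)\alpha_N(u)\psi\approx\alpha_N(F(-\fh)u)\psi .
\]
The left sides vanish because $G\ge0$. The vectors $F(\fh)u$ are dense in the range of $P_-$. Since $0$ is not an eigenvalue of $\fh$, the vectors $F(-\fh)u$ are dense in the range of $P_+$. This proves \eqref{Sea}.

\step{4} Let $\mathfrak F$ be the fermionic Fock space of particles in $P_+L^2(\R)$ and holes in $P_-L^2(\R)$, with vacuum $\Omega$. It carries canonically anticommuting fields $\alpha^\#(u)$ with $\alpha^*(P_-u)\Omega=\alpha(P_+u)\Omega=0$. Its Hamiltonian $\fG=d\Gamma(|\fh|)\ge0$ satisfies
\[
e^{it\fG}\alpha^\#(u)e^{-it\fG}=\alpha^\#(e^{it\fh}u).
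\]
We show that, for polynomials $p_i$ in the fields and $s_i>0$,
\begin{equation}\label{Imag}
\la\psi,p_1(\alpha_N)e^{-s_1G}\cdots e^{-s_{k-1}G}p_k(\alpha_N)\psi\ra\to\la\Omega,p_1(\alpha)e^{-s_1\fG}\cdots e^{-s_{k-1}\fG}p_k(\alpha)\Omega\ra .
\end{equation}

Given a polynomial $p$, split each field according to $P_\pm$ and move the operators appearing in \eqref{Sea} to the right and their adjoints to the left. The anticommutators are scalars that converge to those of $\alpha$. Therefore $\la p(\alpha_N)\ra_\psi\to\la p(\alpha)\ra_\Omega$.

For $\xi\in\mathfrak F$, write $\varphi\rightsquigarrow\xi$ if $\|\varphi-p(\alpha_N)\psi\|\to\|\xi-p(\alpha)\Omega\|$ for every polynomial $p$. Thus $p(\alpha_N)\psi\rightsquigarrow p(\alpha)\Omega$. The vectors $p(\alpha)\Omega$ are dense in $\mathfrak F$, so by approximation the relation $\rightsquigarrow$ is linear and makes inner products converge. By approximation and Steps 1 and 2, $\varphi\rightsquigarrow\xi$ also implies
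\[
\alpha_N^\#(u)\varphi\rightsquigarrow\alpha^\#(u)\xi,\qquad e^{itG}\varphi\rightsquigarrow e^{it\fG}\xi .
\]
Expanding squared norms and using dominated convergence, we may integrate the second relation against an integrable function of $t$. For $\lambda\ge0$ we have $e^{-s\lambda}=\frac1\pi\int e^{it\lambda}\frac{s\,dt}{s^2+t^2}$. Hence $e^{-sG}\varphi\rightsquigarrow e^{-s\fG}\xi$, and \eqref{Imag} follows.

\step{5} We prove convergence of finite-dimensional distributions. Fix $t_1<\dots<t_k$ and $\delta_0>0$. Let $\phi_1,\dots,\phi_k:\R\to[0,1]$ be compactly supported and constant on the intervals $[j\delta_0,(j+1)\delta_0)$. Put
\[
F_i(\eta)=\prod_{x\in\eta}\big(1-\phi_i(x/\ell)\big).
\]
Let $\delta_0/\delta$ be a positive integer. Consider the finitely many cells $[j\delta,(j+1)\delta)$ on which some $\phi_i$ is non-zero. Let $e_j\in L^2(\R)$ be the normalized indicator of the $j$-th cell, let $\phi_{ij}$ be the value of $\phi_i$ on it, and let $I_j=[j\delta\ell,(j+1)\delta\ell)$. Then $\|e_{I_j}-\cI e_j\|\to0$. Define
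\[
p_i^\delta(\alpha)=\prod_j\big(1-\phi_{ij}\alpha^*(e_j)\alpha(e_j)\big),\qquad \widetilde F_i=\prod_j\big(1-\phi_{ij}a^*(e_{I_j})a(e_{I_j})\big),
\]
so that $\|\widetilde F_i-p_i^\delta(\alpha_N)\|\to0$.

The operator $\cN^\perp=\sum_j\big(\cN_{I_j}-a^*(e_{I_j})a(e_{I_j})\big)$ has non-negative integer eigenvalues and commutes with $F_i$ and $\widetilde F_i$. Both of these lie between $0$ and $1$, and they agree on the kernel of $\cN^\perp$. By Lemma \ref{Local}(a), for a suitable $m$ and large $N$,
\[
(F_i-\widetilde F_i)^2\le\cN^\perp\le\delta^2\ell^2K_{[-m\ell,m\ell]} .
\]
Proposition \ref{PropA} now gives, for $s>0$ and every $M$,
\[
\|(F_i-\widetilde F_i)e^{-sG}\|\le C(M)\delta+e^{-sM}.
\]
Since $\psi=e^{-G}\psi$, this bound lets us replace the $F_i$ by the $\widetilde F_i$ in \eqref{Multi}, one at a time. Together with \eqref{Semi} and \eqref{Imag} it yields
\begin{equation}\label{Delta}
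\lim_{\delta\to0}\limsup_{N\to\infty}\Big|\E\Big[\prod_iF_i(\eta_{\lfloor\tau t_i\rfloor})\Big]-\la\Omega,p_1^\delta e^{-(t_2-t_1)\fG}p_2^\delta\cdots p_k^\delta\,\Omega\ra\Big|=0 .
\end{equation}

We evaluate the second term by Wick's theorem. The non-zero contractions are
\[
\la\Omega,\alpha^*(u)e^{-s\fG}\alpha(u')\Omega\ra=\la u',e^{s\fh}P_-u\ra,\qquad \la\Omega,\alpha(u)e^{-s\fG}\alpha^*(u')\Omega\ra=\la u,e^{-s\fh}P_+u'\ra .
\]
Let $A_{t,t'}$ be the operator with kernel $A(t,\cdot\,;t',\cdot)$. It equals $e^{(t-t')\fh}P_-$ for $t\ge t'$ and $-e^{(t-t')\fh}P_+$ for $t<t'$. So the second term in \eqref{Delta} is
\[
\sum_{n\ge0}\frac{(-1)^n}{n!}\sum_{(i_1,j_1),\dots,(i_n,j_n)}\ \prod_{b=1}^n\phi_{i_bj_b}\cdot\det\big[\la e_{j_b},A_{t_{i_b},t_{i_{b'}}}e_{j_{b'}}\ra\big]_{b,b'=1}^n .
\]
The kernel $A$ is continuous in its space variables. By Hadamard's inequality and dominated convergence, these Riemann sums converge as $\delta\to0$ to the Fredholm series of $A$, whose value is $\E\prod_i\prod_j\big(1-\phi_i(\mathcal A_j(t_i))\big)$.

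It follows that the numbers of rescaled particles in bounded intervals with rational endpoints converge jointly in law. By Proposition \ref{PropA}, the expected number of particles to the right of $m\ell$ is at most $C/m$. So the same holds for half-lines $[y,\infty)$. In particular the total number of particles tends to infinity. Finally, $X_k\ge y\ell$ exactly when $[y\ell,\infty)$ contains at least $k$ particles. Thus the finite-dimensional distributions of $\ell^{-1}X_k(\lfloor\tau t\rfloor)$, $k\ge1$, converge to those of $\mathcal A$.

\step{6} It remains to prove tightness. Fix $k$, write $X=X_k$, and let $\nu$ be the distance travelled by $X$ in one unit of time. We claim that $\E\nu^4\le C$.

For the six-vertex chain $\nu\le4$. For interacting steps, let $\mathcal J(\eta,\eta')=J(\eta,\eta')$ if $\eta'$ is obtained by moving the $k$-th point of $\eta$, and let $\mathcal J(\eta,\eta')=0$ otherwise. Each row and column has at most two non-zero entries, so $\|\mathcal J\|\le C$. Therefore
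\[
\E\binom{\nu}{j}=\int_{0<s_1<\dots<s_j<1}\la\psi,\mathcal J\Theta^{s_2-s_1}\mathcal J\cdots\Theta^{s_j-s_{j-1}}\mathcal J\psi\ra\,ds\le\frac{C^j}{j!},
\]
which proves the claim.

By reversibility, $\E[X(j+1)\mid\eta_j]=\E[X(j-1)\mid\eta_j]$ for integer $j$. Hence
\[
X(j+1)-X(j-1)=\big(X(j+1)-\E[X(j+1)\mid\eta_j]\big)-\big(X(j-1)-\E[X(j-1)\mid\eta_j]\big).
\]
Sum this over odd $j$. The first brackets are martingale differences, the second are reversed martingale differences, and all are bounded in $L^4$. Burkholder's inequality gives $\E|X(j)-X(0)|^4\le Cj^2$. Since $\tau\asymp\ell^2$, Kolmogorov's criterion shows that the rescaled linear interpolation of $X$ between integer times is tight. On $O(\tau)$ unit intervals, the largest distance between $X$ and its interpolation has fourth moment $O(\ell^2)=o(\ell^4)$. Together with Step 5, this proves both theorems. \qed

\section{Asymptotic analysis: Part I}\label{S4}
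In this section we prove Propositions \ref{PropA} and \ref{PropB} for interacting steps. Operator inequalities are understood as inequalities of quadratic forms on $\F_\Lambda$.

\subsection{Proof of Proposition \ref{PropA}}\label{S4.1}
For integers $m\ge1$ put
\[
Q_m=K_{[-md,\infty)}+\sum_{x>0}v_xn_x .
\]
We will prove that, with $C$ independent of $m$ and $N$,
\begin{equation}\label{Coer}
Q_m\le C(H-E_0)+Cm^{5/2}\ell^{-2}.
\end{equation}
Both claims of the proposition follow from \eqref{Coer} and \eqref{vbounds}.

\step{1} We first define the removal of particles. Let $\theta_x=0$ for $x\le-(m+2)d$, let $\theta_x=\pi/2$ for $x\ge-(m+1)d$, and let $\theta$ be linear in between. The second quantization of $f\mapsto(f\cos\theta)\oplus(f\sin\theta)$ is an isometry $\mathcal U:\F_\Lambda\to\F_\Lambda\otimes\F_\Lambda$. For a number-conserving $X$ put
\[
X'=\mathcal U^*(X\otimes1)\mathcal U,\qquad X''=\mathcal U^*(1\otimes X)\mathcal U .
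\]
Both maps are linear, preserve order and fix the identity. They also have the following properties.
\begin{itemize}
\item $d\Gamma(h)'=d\Gamma(\cos\theta\,h\cos\theta)$ and $d\Gamma(h)''=d\Gamma(\sin\theta\,h\sin\theta)$.
\item If $\theta=0$ on $I$, then $\Phi_I'=\Phi_I$ and $\Phi_I''=0$. If $\theta=\pi/2$ on $I$, the reverse holds.
\item Each of $\pm\Phi_I$, $\pm\Phi_I'$ and $\pm\Phi_I''$ is at most $\|\Phi_I\|P_I$, since $\mathcal U$ conserves the total number of particles in $I$.
\end{itemize}
From $H\ge E_0$ we get $H'\ge E_0$. Since $\cV=\cV'+\cV''$, it follows that
\begin{equation}\label{Split}
H-E_0\ \ge\ H-H'=(K+W)''+\cV''-(K'+K''-K)+(W-W'-W'').
\end{equation}

\step{2} We estimate the four terms on the right of \eqref{Split}. Write
\[
Y_m=Q_{m+3}-Q_m=K_{[-(m+3)d,-md]} .
\]
Each $k_x''$ is non-negative, and $k_x''=k_x$ for $x\ge-md$. Stability therefore gives
\[
(K+W)''\ge\kappa K''\ge\kappa K_{[-md,\infty)} .
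\]
Next,
\[
K'+K''-K=\sum_x\big(1-\cos(\theta_{x+1}-\theta_x)\big)(a_x^*a_{x+1}+a_{x+1}^*a_x)\le C\ell^{-2}\cN_{[-(m+2)d,0]} .
\]
Combining this with \eqref{vbounds} and Lemma \ref{Local}(c), we obtain
\begin{align*}
\cV''-(K'+K''-K)&\ge\sum_{x>0}v_xn_x-Cm\ell^{-2}\cN_{[-(m+2)d,0]}\\
&\ge\sum_{x>0}v_xn_x-\tfrac\kappa2\big(K_{[-md,\infty)}+Y_m\big)-Cm^{5/2}\ell^{-2}.
\end{align*}

Only intervals that meet $[-(m+2)d,-(m+1)d]$ contribute to $W-W'-W''$. Those with $r\le d$ sites lie in $[-(m+3)d,-md]$, and each bond belongs to at most $r$ of them. For each $r>d$ there are at most $2r$ such intervals. By Lemma \ref{Local}(a) and condition (1),
\[
W-W'-W''\ge-C\sum_{r\le d}r^3\|\Phi_r\|\,Y_m-C\sum_{r>d}r\|\Phi_r\|\ge-CY_m-C\ell^{-2}.
\]

\step{3} Inserting these bounds into \eqref{Split} gives
\[
\tfrac\kappa2Q_m\le(H-E_0)+C(Q_{m+3}-Q_m)+Cm^{5/2}\ell^{-2}.
\]
Add $CQ_m$ to both sides and divide. For some $\vartheta\in(0,1)$ independent of $m$ and $N$, we get
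\[
Q_m\le\vartheta Q_{m+3}+C(H-E_0)+Cm^{5/2}\ell^{-2}.
\]
For fixed $N$, the form $Q_m$ does not depend on $m$ once $md\ge N$. Iterating the last inequality and summing the geometric series yields \eqref{Coer}. \qed

\subsection{Proof of Proposition \ref{PropB}}\label{S4.2}
Take $f(x)=\ell^{-1/2}u(x/\ell)$, and choose $m$ with $\operatorname{supp}u\subset(-m+1,m-1)$. Let
\[
(hf)(x)=2f(x)-f(x-1)-f(x+1)+v_xf(x).
\]
As forms on $\F_\Lambda$,
\begin{equation}\label{Comm}
[G,a^*(f)]=a^*(\ell^2hf)+\ell^2\sum_I[\Phi_I,a^*(f_I)],\qquad f_I:=f\mathbf 1_I .
\end{equation}
By \eqref{Vass}, $\ell^2v_x-x/\ell\to0$ uniformly for $|x|\le m\ell$. Taylor's formula then gives $\|\ell^2hf-\cI\fh u\|\to0$.

Let $I$ meet the support of $f$ and have $r\le\ell$ sites. Then $\|f_I\|\le C(r/\ell)^{1/2}$. The norm of $P_Ia^*(f_I)a^*(e_I)|\varnothing\ra$ is the distance from $f_I$ to the multiples of $e_I$, which is at most $C(r/\ell)^{3/2}$. Lemma \ref{Local}(b) gives
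\[
\|P_Ia^*(f_I)\varphi\|\le Cr^{3/2}\ell^{-1/2}\big(\|K_I^{1/2}\varphi\|+\ell^{-1}\|\cN_I^{1/2}\varphi\|\big).
\]
We also have $\Phi_I=P_I\Phi_IP_I$ and $P_Ia(f_I)=P_Ia(f_I)P_I$. With Lemma \ref{Local}(a), this yields
\begin{align*}
|\la\chi,[\Phi_I,a^*(f_I)]\varphi\ra|&\le\|\Phi_r\|\,\|P_I\chi\|\big(\|P_Ia^*(f_I)\varphi\|+\|f_I\|\,\|P_I\varphi\|\big)\\
&\le C\|\Phi_r\|r^{5/2}\ell^{-1/2}\|K_I^{1/2}\chi\|\big(\|K_I^{1/2}\varphi\|+\ell^{-1}\|\cN_I^{1/2}\varphi\|\big).
\end{align*}
By the Cauchy--Schwarz inequality and \eqref{Nbound}, the sum over these intervals is at most
\[
C\|\Phi_r\|r^{7/2}\ell^{-5/2}\|\chi\|_m\|\varphi\|_m .
\]
For each $r>\ell$, at most $Cr$ intervals contribute, and each commutator has norm at most $C\|\Phi_r\|$. So the matrix element of the last term of \eqref{Comm} is bounded by $\varepsilon_N\|\chi\|_m\|\varphi\|_m$, where
\[
\varepsilon_N=C\sum_rr^3\|\Phi_r\|\min\big\{1,(r/\ell)^{1/2}\big\}\longrightarrow0 .
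\]
This proves \eqref{B1}. Together with Proposition \ref{PropA} it also proves \eqref{B2}, since replacing $f$ by $\cI u$ changes $\Pi_M[G,a^*(f)]\Pi_M$ by at most $2M\|f-\cI u\|$ in norm. \qed

\section{Asymptotic analysis: Part II}\label{S5}
In this section we prove Propositions \ref{PropA} and \ref{PropB} for the six-vertex model. The operator $T$ is a product of local terms rather than a sum, so the iteration of Section \ref{S4.1} has to be run on eigenvalues.

\subsection{Preliminary results}\label{S5.1}
We will need to vary the gates. Fix $\delta,C_0>0$. An array $(\rho_x,w_x,v_x)_{-N<x<N}$ is \emph{admissible} if
\[
\rho_x,w_x\in[\delta,1-\delta],\qquad |v_x|\le C_0|x|\ell^{-3},\qquad v_x\ge0\text{ for }x\ge0 .
\]
The constants in this subsection are uniform over admissible arrays. Put $q_x=k_x+|v_x|\cN_x$. The operators $S_x$, $k_x$ and $\cN_x$ commute, and
\begin{equation}\label{Gate}
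\|S_x^{\pm1}\|\le C,\qquad (S_x-1)^2\le C|S_x-1|\le Cq_x,\qquad -\log g_x\ge ck_x .
\end{equation}
For $y\le N$, let $B_y$ be obtained from $B$ by deleting the gates $S_x$ with $x\ge y$. Put $L(y)=\log\|B_y\|^2$. Thus $B_N=B$, and $B_y$ is supported on the sites $x\le y$.

\begin{lemma}\label{Pull}
Let $-N+1<y<z\le N$ and $\widehat B=B_z/\|B_z\|$.
\begin{enumerate}
\item[(a)] Let $y\le x<z$. Suppose that $\varphi=\widehat B^*\chi$ and $x$ is even, or that $\varphi=\widehat B\chi$ and $x$ is odd. Then
\[
\la k_x\ra_\varphi\le C\la k_x\ra_\chi+C\sum_{x'=x\pm1,\ x'<z}\|(S_{x'}-1)\varphi\|^2 .
\]
\item[(b)] We have $\|B_y\|\le C\|B\|$, and for all $\chi,\varphi$
\[
|\la\chi,(B_z-B_y)\varphi\ra|\le C\|B\|\Big(\sum_{x=y-1}^{z-1}\la q_x\ra_\chi\Big)^{1/2}\Big(\sum_{x=y-1}^{z-1}\la q_x\ra_\varphi\Big)^{1/2}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $x$ be even; the other case is symmetric. Let $Z$ be the product of the gates $S_{x\pm1}$ present in $B_z$. In $Z^{-1}\widehat B^*$ these gates cancel, and all remaining gates commute with $k_x$. Hence
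\[
\|k_x^{1/2}Z^{-1}\varphi\|=\|Z^{-1}\widehat B^*k_x^{1/2}\chi\|\le C\|k_x^{1/2}\chi\| .
\]
It remains to note that $\|(Z^{-1}-1)\varphi\|\le C\sum_{x'}\|(S_{x'}-1)\varphi\|$.

(b) Deleting the single gate $S_y$ from $B$ changes the norm by a bounded factor, since an even gate can be moved to the left end of the product and an odd gate to the right end. What remains is the tensor product of $B_y$ with an operator that fixes the empty state. So $\|B_y\|\le C\|B\|$.

For the second claim, write $B_z-B_y=\sum_{x=y}^{z-1}(B_{x+1}-B_x)$. For even $x$ the summand is $(S_x-1)B_x$. The operator $Z=|S_x-1|^{1/2}$ commutes with all gates of $B_x$ except $S_{x-1}$, so $ZB_x=B_xS_{x-1}^{-1}ZS_{x-1}$. By \eqref{Gate},
\begin{align*}
|\la\chi,(S_x-1)B_x\varphi\ra|&\le C\|B\|\,\|Z\chi\|\big(\|Z\varphi\|+\|(S_{x-1}-1)\varphi\|\big)\\
&\le C\|B\|\,\la q_x\ra_\chi^{1/2}\la q_x+q_{x-1}\ra_\varphi^{1/2}.
\end{align*}
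For odd $x$ the summand is $B_x(S_x-1)$, and the roles of $\chi$ and $\varphi$ are exchanged. We conclude by the Cauchy--Schwarz inequality.
\end{proof}

The next lemma says that the top eigenvalue hardly depends on the gates near the edge.

\begin{lemma}\label{Insens}
Put $y_m=-2md$. For each fixed $m\ge1$ and large $N$,
\[
|L(y_m)-L(N)|\le C(m)\ell^{-2}.
\]
\end{lemma}

\begin{proof}
We work with all $1\le m\le d$, and the constants do not depend on $m$. By \emph{singular vectors} of $B_z$ we mean unit vectors $\xi,\xi'$ with $B_z\xi=\|B_z\|\xi'$ and $B_z^*\xi'=\|B_z\|\xi$.

\step{1} Let $y=y_m<z\le N$, and let $\xi,\xi'$ be singular vectors of $B_z$. We show that
\begin{equation}\label{Kin}
\cK:=\la K_{[y+1,z]}\ra_\xi+\la K_{[y+1,z]}\ra_{\xi'}\le C\big(L(y)-L(z)\big)+Cm^{5/2}\ell^{-2}.
\end{equation}

Let $\cE_0$ and $\cO_0$ be the products of the even and of the odd gates with $y\le x<z$, so that $B_z=\cE_0B_y\cO_0$. The entire function
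\[
F(\zeta)=\la\xi',\cE_0^{-\zeta}B_z\cO_0^{-\zeta}\xi\ra
\]
is bounded in modulus by $\|B_z\|$ on $\operatorname{Re}\zeta=0$ and by $\|B_y\|$ on $\operatorname{Re}\zeta=1$. By the three lines theorem, $|F(\zeta)|\le\|B_z\|^{1-\zeta}\|B_y\|^{\zeta}$ for $\zeta\in[0,1]$, with equality at $\zeta=0$. Put $\xi_x=\xi$ for odd $x$ and $\xi_x=\xi'$ for even $x$. Differentiating at $\zeta=0$ gives
\[
\sum_{y\le x<z}\la-\log R_x\ra_{\xi_x}\le L(y)-L(z).
\]
By \eqref{Gate}, $-\log R_x\ge cq_x-2\max(-v_x,0)\,\cN_x$. By Lemma \ref{Pull}(a) and \eqref{Gate}, $\cK\le C\sum_{y\le x<z}\la q_x\ra_{\xi_x}$. Therefore
\[
\cK\le C\big(L(y)-L(z)\big)+Cm\ell^{-2}\big(\la\cN_{[y,\min(z,0)]}\ra_\xi+\la\cN_{[y,\min(z,0)]}\ra_{\xi'}\big).
\]
Bound $n_y$ by $1$ and apply Lemma \ref{Local}(c) to the remaining sites. The last term is then at most $\cK/2+Cm^{5/2}\ell^{-2}$, which proves \eqref{Kin}.

\step{2} Let $m<d$, $z=y_m$ and $y=z-d$. Choose singular vectors $\xi,\xi'$ of $B_z$ with no particles to the right of $z$. Let $\cK$ be the quantity in \eqref{Kin} for the pair $y_{m+1}<z$. We show that
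\begin{equation}\label{Ext}
L(z)-L(N)\le C\cK+Cm^{5/2}\ell^{-2}.
\end{equation}

We extend $\xi$ and $\xi'$ across $z$ by a partial reflection. For $y\le x\le z$ put $\theta_x=\pi(x-y)/(4d)$. For $f$ supported on the sites $x\le z$, define $\omega f=f$ to the left of $y$,
\[
(\omega f)(x)=f(x)\cos\theta_x,\qquad(\omega f)(2z+1-x)=f(x)\sin\theta_x\qquad\text{for }y\le x\le z,
\]
and $\omega f=0$ elsewhere. Then $\omega$ is an isometry, and $(\omega f)(z)=(\omega f)(z+1)$. Let $I=[y-1,z]$, which lies in $[y_{m+1}+1,z]$. The product rule and the bound on $v$ give
\[
\Gamma(\omega)^*\Big(\sum_{x\ge y-1}q_x\Big)\Gamma(\omega)\le C\big(K_I+m\ell^{-2}\cN_I\big).
\]
Indeed, both sides are additive second quantizations, so it suffices to check this for one particle. The sum $\sum_{x=y-1}^{z-1}q_x$ obeys the same bound. By Lemma \ref{Local}(c), the expectation of the right side in $\xi$ or in $\xi'$ is at most $C\cK+Cm^{5/2}\ell^{-2}$.

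The map $\omega$ is the identity on the sites $x\le y$, where $B_y$ acts. Hence
\[
\la\Gamma(\omega)\xi',B_y\Gamma(\omega)\xi\ra=\la\xi',B_y\xi\ra .
\]
Using Lemma \ref{Pull}(b), replace $B_y$ by $B$ on the left and by $B_z$ on the right. We obtain
\[
\|B\|\ge\operatorname{Re}\la\Gamma(\omega)\xi',B\,\Gamma(\omega)\xi\ra\ge\|B_z\|-C\|B\|\big(\cK+m^{5/2}\ell^{-2}\big),
\]
and \eqref{Ext} follows.

\step{3} Put $L_m=L(y_m)-L(N)$. Combining \eqref{Kin} and \eqref{Ext}, we get
\[
L_m\le C(L_{m+1}-L_m)+Cm^{5/2}\ell^{-2}.
\]
Hence $L_m\le\vartheta L_{m+1}+Cm^{5/2}\ell^{-2}$ for $m<d$, with a constant $\vartheta\in(0,1)$. By Lemma \ref{Pull}(b), $L_d\le C$. Iterating gives
\[
L_m\le Cm^{5/2}\ell^{-2}+C\vartheta^{d-m}.
\]
The lower bound $L_m\ge-Cm^{5/2}\ell^{-2}$ is \eqref{Kin} with $z=N$.
\end{proof}

\subsection{Proof of Proposition \ref{PropA}}\label{S5.2}
Fix $m$ and $M$. Modify the odd gates with $x\ge y_m$ by replacing $(\rho_x,w_x)$ with $(\sqrt{\rho_x},\sqrt{w_x})$, and by halving $v_x$ when $x>0$. The new array is admissible, and its operator $\widetilde B$ satisfies $B=\widetilde BY^{1/2}$, where
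\[
Y=\prod_{x\ge y_m\text{ odd}}g_x^{1/2}\prod_{x>0\text{ odd}}e^{-v_x\cN_x/2}.
\]
The two arrays agree to the left of $y_m$. Lemma \ref{Insens}, applied to each of them, gives $\|\widetilde B\|^2\le e^{C\ell^{-2}}\|B\|^2$. Therefore $\Theta\le e^{C\ell^{-2}}Y$. Since the logarithm is operator monotone,
\begin{equation}\label{Odd}
\sum_{x\ge y_m\text{ odd}}k_x+\sum_{x>0\text{ odd}}v_x\cN_x\le-C\log\Theta+C\ell^{-2}.
\end{equation}
Taking the expectation in $\psi$ and using \eqref{vbounds} proves the second claim of the proposition.

Now let $\varphi=\Pi_M\varphi$ be a unit vector. Then $\la-\log\Theta\ra_\varphi\le2M/\tau$, so \eqref{Odd} bounds the odd bonds:
\[
\sum_{x\ge y_m\text{ odd}}\la k_x\ra_\varphi\le C\ell^{-2}.
\]
For the even bonds, put $\widehat B=B/\|B\|$ and $\chi=\widehat B\Theta^{-1}\varphi$. Then $\widehat B^*\chi=\varphi$ and $\|\chi\|^2\le2$. Moreover, $\chi$ lies in the spectral subspace $\widehat B\widehat B^*\ge1-M/\tau$. The proof of \eqref{Odd}, with the parities exchanged, gives
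\[
\sum_{x\ge y_m\text{ even}}\la k_x\ra_\chi\le C\ell^{-2}.
\]
For $|x|\le m\ell+1$ we have $(S_x-1)^2\le Ck_x+Cv_x^2\le Ck_x+C\ell^{-4}$. Summing Lemma \ref{Pull}(a) over the even $x$ with $|x|\le m\ell$, we conclude that $\la K_{[-m\ell,m\ell]}\ra_\varphi\le C\ell^{-2}$. \qed

\subsection{Proof of Proposition \ref{PropB}}\label{S5.3}
Let $\mathsf t$ be the restriction of $T$ to the one-particle sector.

\step{1} We construct a regular sequence $f$ such that
\begin{equation}\label{One}
\|f-\cI u\|\to0,\qquad \|\tau(1-\mathsf t)f-\cI\fh u\|\to0 .
\end{equation}

Let $\mathsf t_0$ be the analogue of $\mathsf t$ on $\Z$ with $v=0$. It preserves the two-dimensional space of functions $e^{ikx}p(x)$ with $p$ of period $2$. On this space
\[
\cO^2=\rho_o+(1-\rho_o)\pi_o,\qquad \cE^2=\rho_e+(1-\rho_e)\pi_e,
\]
where $\pi_o$ and $\pi_e$ average over the odd and the even bonds. These are projections of rank one, with $\operatorname{tr}\pi_o\pi_e=\cos^2k$. So $\mathsf t_0$ has determinant $\rho_o\rho_e$ and trace
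\[
1+\rho_o\rho_e-(1-\rho_o)(1-\rho_e)\sin^2k .
\]
Near $k=0$ its top eigenvalue is therefore simple and equals $1-Dk^2+O(k^4)$. The eigenvector is analytic in $k$ and has the form
\[
p=1+ik\,p_1+(ik)^2p_2+O(k^3),
\]
with $p_1,p_2$ of period $2$. Define
\[
f(x)=\ell^{-1/2}\big[u(x/\ell)+\ell^{-1}p_1(x)u'(x/\ell)+\ell^{-2}p_2(x)u''(x/\ell)\big].
\]
This sequence is regular, and $\|f-\cI u\|\to0$. By Fourier inversion,
\[
(1-\mathsf t_0)f(x)=-D\ell^{-5/2}u''(x/\ell)+O(\ell^{-7/2})\qquad\text{uniformly in }x .
\]
Each of the four layers of $T=\cO\cE\cE\cO$ changes a regular sequence by $O(\ell^{-3/2})$ and carries a factor $e^{-v/2}$. Hence
\[
(\mathsf t-\mathsf t_0)f(x)=-\frac{2\sigma x}{N}f(x)+o(\ell^{-5/2}).
\]
Since $2\sigma/N=D\ell^{-3}$ and all these functions are supported on $O(\ell)$ sites, \eqref{One} follows.

\step{2} We show that for regular $f$ there is $m$ such that, for all $\chi,\varphi$,
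\begin{equation}\label{Inter}
\big|\la\chi,\big(\Theta a^*(f)-a^*(\mathsf tf)\Theta\big)\varphi\ra\big|\le C\ell^{-5/2}\|\chi\|_m\|\varphi\|_m .
\end{equation}

Let $s_x$ be the one-particle block of $S_x$. Put $P_x=n_xn_{x+1}$ and $\gamma_x=\sqrt{w_x/\rho_x}-1$. Then $S_x=(1+\gamma_xP_x)\Gamma(s_x)$. For $f'$ supported on $\{x,x+1\}$, a check on the four local states gives
\[
S_xa^*(f')=(1+\gamma_xP_x)\,a^*(s_xf')\,S_x .
\]
Move $a^*(f)$ through the four layers of $T$ using this identity. The difference $Ta^*(f)-a^*(\mathsf tf)T$ becomes a sum, over the layers and over their gates $x$, of terms
\[
\gamma_x\,XP_xa^*(f')Y=\gamma_x\,\big(XP_xX^{-1}\big)\,T\,\big(Y^{-1}P_xa^*(f')Y\big).
\]
Here $T=XY$ is a splitting between layers, and $f'$ is the restriction to $\{x,x+1\}$ of a regular sequence. Only $|x|\le C\ell$ contribute. In the two brackets, all gates outside a light cone cancel. So both brackets are supported in an interval $I=I_x$ of at most ten sites, and within them we may keep only the gates in $I$.

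The adjoint of the first bracket has bounded norm and vanishes on states with at most one particle in $I$. The second bracket has norm $O(\ell^{-1/2})$ and annihilates $|\varnothing\ra$. The gates in $I$ change $e_I$ by $O(\ell^{-2})$, and $P_xa^*(f')a^*(e_I)|\varnothing\ra$ has norm at most $|f'(x+1)-f'(x)|$. So the second bracket maps $a^*(e_I)|\varnothing\ra$ to a vector of norm $O(\ell^{-3/2})$.

By Lemma \ref{Local}(b) and $\|\Theta\|=1$, the left side of \eqref{Inter} is at most
\[
C\sum_{|x|\le C\ell}\|K_{I_x}^{1/2}\chi\|\big(\ell^{-1/2}\|K_{I_x}^{1/2}\varphi\|+\ell^{-3/2}\|\cN_{I_x}^{1/2}\varphi\|\big).
\]
The Cauchy--Schwarz inequality and \eqref{Nbound} give \eqref{Inter}.

\step{3} We have
\[
[G,a^*(f)]=a^*\big(\tau(1-\mathsf t)f\big)\Theta-\tau\big(\Theta a^*(f)-a^*(\mathsf tf)\Theta\big).
\]
The bound \eqref{B1} follows from \eqref{One} and \eqref{Inter}. The limit \eqref{B2} follows from the same estimates, Proposition \ref{PropA} and $\|(\Theta-1)\Pi_M\|\le M/\tau$. \qed

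\section{Proofs of statements from Sections \ref{S1} and \ref{S2}}\label{S6}

\begin{proof}[Proof of Lemma \ref{Local}]
(a) The operator $K_I$ is the second quantization of the Neumann Laplacian on $I$. This Laplacian has kernel spanned by $e_I$, and for $r\ge2$ its spectral gap is $4\sin^2(\pi/2r)\ge4/r^2$. The operator $\cN_I-a^*(e_I)a(e_I)$ counts the particles in the remaining modes, which gives the second inequality. It commutes with $\cN_I$ and is at least $\cN_I-1$, which gives the first.

(b) Decompose the Fock space of $I$ into the empty state, the one-particle state $e_I$, and their orthogonal complement. The projection onto $e_I$ is at most $\cN_I$. The projection onto the complement is at most $\cN_I-a^*(e_I)a(e_I)$. Now use (a) and the triangle inequality.

(c) Put $p=\max\{1,\lfloor\ell\sqrt{\varepsilon/m}\rfloor\}$. Cut $I$ into at most $1+2C_0m^{3/2}\varepsilon^{-1/2}$ intervals $I'$, each with at most $p$ sites. By (a), $m\ell^{-2}\cN_{I'}\le m\ell^{-2}+\varepsilon K_{I'}$. Sum over $I'$.
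\end{proof}

\begin{proof}[Proof of the claims in Remark \ref{Examples}]
(a) We have
\[
\la K+W\ra_\varphi=\frac12\sum_{\eta\sim\eta'}J(\eta,\eta')|\varphi(\eta)-\varphi(\eta')|^2+\sum_\eta\Big(2|\eta|-\sum_{\eta'\sim\eta}J(\eta,\eta')+W(\eta,\eta)\Big)|\varphi(\eta)|^2 .
\]
A configuration $\eta$ has at most $2|\eta|$ neighbours. Comparing term by term with the case $W=0$ gives $K+W\ge\kappa K$. A pair potential $U$ corresponds to $\Phi_r=U(r-1)n_1n_r$.

(b) By Lemma \ref{Local}(a), $\pm W\le\frac14\sum_rr^3\|\Phi_r\|K\le K/8$. Also $|J-1|\le\sum_rr\|\Phi_r\|<1$.

(c) Here $1-q\le J\le1$, so by (a) it suffices to check summability. For a given bond, let $J_i$ be the value of $J$ after the particles at distance greater than $i$ from the bond have been deleted. Then $J_0=1$. The difference $J_i-J_{i-1}$ depends on $2i+2$ sites, vanishes unless they contain a second particle, and is $O(q^i)$. This gives a representation of $W$ with $\|\Phi_{2i+2}\|=O(q^i)$.

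(d) On two sites, $k_x-2\Delta n_xn_{x+1}$ and $k_x$ have the same eigenvectors. Their eigenvalues are $0,0,2,2(1-\Delta)$ and $0,0,2,2$. So condition (3) holds with $\kappa=\min(1,1-\Delta)$.
\end{proof}

\section{Comparison to previous works}\label{S7}

\subsection{Solvable ensembles}
For $W=0$, the paths in Theorem \ref{Main1} are free fermions and the theorem reduces to a one-particle problem. Free fermions in a general confining potential are treated by Deleporte and Lambert \cite{DL}. The representation of the Airy process by free fermions in a linear potential, with which Step 5 of Section \ref{S3.2} ends, is due to Pr\"ahofer and Spohn \cite{PS02}. Area-tilted non-intersecting paths without further interaction are studied in \cite{IVW18,DS}. Unlike our results, the work on lozenge tilings \cite{AH25} allows curved boundaries.

The proof in \cite{Dim20} expands a joint Laplace transform in contour integrals. Its main difficulty is a cross term that records the failure of the determinantal structure. In our argument the corresponding object is the sum of commutators in \eqref{Comm}. It is estimated by an energy inequality rather than summed, so its strength plays no role.

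The route of \cite{ACH24a} combines one-point asymptotics with a Gibbs property and the characterization theorem of Aggarwal and Huang \cite{AH26}. Once tightness and curvature are known, that theorem identifies the limit up to an affine shift. For our models no one-point input is available. Both tightness and the absence of a shift come from $G\ge0$. For recent work on edge fluctuations in the domain-wall six-vertex model and in spin chains, see \cite{DW26} and \cite{Kra26}.

\subsection{Origin of the ideas}
The physical mechanism is the one proposed in \cite{FPS04,Ste19}: the steps near a facet are dilute, and exclusion suppresses their short-range interaction. Our contribution is to prove that the edge is dilute in the required sense (Proposition \ref{PropA}) without knowing anything about the adjacent bulk, and to derive the multi-point limit from this.

Several tools are borrowed. The isometry $\mathcal U$ is the geometric localization in Fock space of Derezi\'nski and G\'erard \cite{DG99} and Lewin \cite{Lew11}. The iteration in Sections \ref{S4.1} and \ref{S5.1} is Widman's hole-filling device from elliptic regularity theory \cite{Wid71}. Step 3 of Section \ref{S3.2} is an asymptotic form of the uniqueness of the ground state of a free Fermi gas without zero modes \cite{BR97}. The martingale decomposition in Step 6 goes back to Lyons and Zheng, and we use it in the discrete form of \cite{NPSS06}.

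\end{document}
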